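# The Landau–Widom law in every dimension: uniform asymptotics, sharp remainder and third term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotics of the eigenvalues of the space–frequency limiting operator for two bounded Lipschitz sets in $\mathbb R^d$, throughout the range in which they are not exponentially close to 0 or 1. For a class containing all convex and all piecewise smooth Lipschitz sets, we obtain the counting function with a remainder of optimal order and identify the next coefficient. For two intervals this gives the decay law observed numerically by Osipov for prolate spheroidal eigenvalues. We also find the third term of the Widom–Sobolev trace formula, and hence the area term in the entanglement entropy of the free Fermi gas.

## 1. Introduction

Let $\mathcal F$ be the unitary Fourier transform and $D=-i\nabla$. Throughout, $A,B\subset\mathbb R^d$ are nonempty bounded open sets that are locally subgraphs of Lipschitz functions. For $d=1$ they are finite unions of intervals with disjoint closures. For $c\ge1$ let $\mu_0\ge\mu_1\ge\cdots$ be the nonzero eigenvalues of
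$$T_c=1_A\,1_{cB}(D)\,1_A .$$
Their sum is $Vc^d$, where $V=(2\pi)^{-d}|A||B|$. We study
$$N_c(L)=\#\Big\{j:\ \mu_j>\frac1{1+e^L}\Big\},\qquad L\in\mathbb R .$$

### Previous results

For $A=B=(-1,1)$ the eigenfunctions are the prolate spheroidal wave functions. Slepian [14] predicted, and Landau and Widom [10] proved, that $N_c(L)=2c/\pi+\pi^{-2}L\log c+o(\log c)$ for fixed $L$. Osipov [13] observed numerically that $\mu_n\approx e^{-2\delta}$ when
$$n=\frac{2c}{\pi}+\frac{2\delta}{\pi^2}\log\frac{4e\pi c}{|\delta|}\tag{1.1}$$
with $\delta>0$, and proved a corresponding upper bound. Further estimates are due to Bonami and Karoui [4], who determine $\mu_n$ up to polynomial factors beyond the plunge, to Karnik, Romberg and Davenport [7], and to Kulikov [8]. Uniform asymptotics of the associated determinant appear in [5, 1]. From such asymptotics Azimifard [1] obtains $N_c(L)$ with error $O(\log c+L)$ for $6\le L\le C\log c$.

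For general sets, Widom [17] conjectured a two-term formula for $\operatorname{tr}f(T_c)$, with $f$ fixed and remainder $o(c^{d-1}\log c)$. Sobolev [15] proved it. It was applied to entanglement entropy in [11] and extended, for polynomial $f$, to sets of finite perimeter in [6].

When $L$ varies with $c$, the known results for general sets give orders of magnitude. Improving on earlier work such as [12], Kulikov and Dam Larsen [9] proved
$$N_c(L)-N_c(-L)\lesssim c^{d-1}L\log(2c/L),\qquad 1\le L\le c,\tag{1.2}$$
when one set is a finite union of parallelepipeds. Azimifard [2] proved their conjecture that (1.2) holds whenever both boundaries have finite upper Minkowski content.

### New results

Let $\sigma$ be surface measure and $n_A,n_B$ the outer unit normals. Put
$$\gamma(p,q)=|n_A(p)\cdot n_B(q)|,\qquad I=\iint_{\partial A\times\partial B}\gamma\,d\sigma\,d\sigma>0 .$$

**Theorem 1.** As $c/(1+|L|)\to\infty$,
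$$N_c(L)=Vc^d+\frac{c^{d-1}}{(2\pi)^{d+1}}\Big(IL+o(1+|L|)\Big)\log\frac{c}{1+|L|}.$$

For Lipschitz sets this turns (1.2) into an asymptotic equality, in the whole range $L=o(c)$ where the plunge is of lower order than $c^d$.

It also determines individual eigenvalues. If $c\to\infty$ and $j=Vc^d+\Delta c^{d-1}$ with $\Delta=o(c)$, then
$$\log\frac{1-\mu_j}{\mu_j}=L_0+o(1+|L_0|),\qquad L_0=\frac{(2\pi)^{d+1}\Delta}{I\log\big(c/(1+|\Delta|)\big)} .$$
To see this, apply Theorem 1 at $L_0\pm\epsilon(1+|L_0|)$.

The finer results need a little regularity. Write $U(p,t)$ for the open ball. Let $\beta_A(p,t)$ be the least $\beta\ge0$ such that, within $U(p,t)$, the set $A$ differs from $\{(x-p)\cdot n_A(p)<0\}$ only in the slab $|(x-p)\cdot n_A(p)|\le\beta t$. By Rademacher's theorem $\beta_A(p,t)\to0$ as $t\to0$ for almost every $p$. Hence
$$\bar\beta_A(t):=\int_{\partial A}\beta_A(p,t)\,d\sigma(p)\to0 .$$
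Call $A$ **regular** if $\bar\beta_A(t)\lesssim t^\alpha$ for some $\alpha\in(0,1]$.

Piecewise $C^{1,\alpha}$ Lipschitz sets are regular, and so are convex sets. Indeed, the gap between a concave graph and a tangent plane is a nonnegative convex function. On a ball of radius $t$ it is therefore bounded by a sum of second differences of step $\sqrt d\,t$, and these have integral $O(t^2)$.

Let $d_A(x)=\operatorname{dist}(x,\partial A)$. For a unit vector $n$ define
$$K_{A,n}(x)=\int_{\mathbb R}\frac{|1_A(x+\tau n)-1_A(x)|}{\tau^2}\,d\tau ,$$
$$J_A(n)=\lim_{t\to0}\Big(\frac12\int_{d_A>t}K_{A,n}\,dx-\log\frac1t\int_{\partial A}|n\cdot n_A|\,d\sigma\Big).\tag{1.3}$$
The limit exists for regular $A$ (Lemma 1). Set
$$J=\int_{\partial B}J_A(n_B)\,d\sigma+\int_{\partial A}J_B(n_A)\,d\sigma-\iint\gamma\log\gamma\,d\sigma\,d\sigma .$$

**Theorem 2.** Let $A,B$ be regular. For all $c\ge1$ and $|L|\le c$,
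$$N_c(L)=Vc^d+\frac{c^{d-1}L}{(2\pi)^{d+1}}\Big(I\log\frac{2\pi e\,c}{|L|}+J\Big)+O\big(c^{d-1}(1+|L|)\big),$$
where the second term is read as $0$ at $L=0$. If $|L|\to\infty$ and $L/c\to0$, the remainder is $o(c^{d-1}|L|)$.

For $A=B=(-1,1)$ one finds $J_A=2\log2$, $I=4$ and $J=8\log 2$. So if $\mu_n=1/(1+e^{2\delta})$ with $|\delta|\le c/2$, then (1.1) holds with error $O(1+|\delta|)$, on both sides of the plunge. The error is $o(|\delta|)$ when $1\ll|\delta|\ll c$.

For bounded $L$ the order $c^{d-1}$ of the remainder is optimal. For cubes the eigenvalues are products of one-dimensional ones, so $N_c$ increases by $\gtrsim c^{d-1}$ across certain intervals of length $O(1/c)$.

**Theorem 3.** Let $A,B$ be regular. Let $f\in C[0,1]$ with $f(0)=f(1)=0$. Suppose that $\tilde f(L)=f(1/(1+e^L))$ is absolutely continuous and $\int|\tilde f'|(1+|L|)^{d+1}dL<\infty$. Then, as $c\to\infty$,
$$\operatorname{tr}f(T_c)=\frac{c^{d-1}}{(2\pi)^{d+1}}\int_{\mathbb R}\tilde f(L)\Big[I\log c+J-I\operatorname{Re}\frac{\Gamma'}{\Gamma}\Big(\frac12+\frac{iL}{2\pi}\Big)\Big]dL+o(c^{d-1}).$$

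Adding a linear function to $f$ restores the volume term. The von Neumann entropy and all Rényi entropies of positive order are admissible. For two intervals and analytic $f$, the constant term goes back to Basor and Widom [3]. To my knowledge, all three theorems are new for general sets.

### Method

A smoothed form of $N_c(L)$ is an integral, over wave packets, of the value of a weighted extremal problem. The weight varies by the factor $e^{|L|}$, yet the problem is local in frequency (Lemma 5). So $B$ can be replaced by a tangent half-space, where Wiener–Hopf factorization solves the problem exactly for arbitrary $A$.

Several ingredients have precedents. Whitney decompositions and smoothing kernels of threshold-dependent order are used for upper bounds in [9, 2]; the exact cancellation in Lemma 3 also appears in [2]. The Mellin diagonalization in Section 6 is classical [10, 17]. The picture of $\partial B$ as a family of one-dimensional problems is a known heuristic [16].

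## 2. Preliminaries

Implied constants may depend on $A$, $B$ and an arbitrarily large fixed exponent $k$.

### Two projections

Put $R=\sqrt c$, $\mathbf A=RA$, $\mathbf B=RB$, $P=1_{\mathbf A}$ and $Q=1_{\mathbf B}(D)$. Then $T=PQP$ is unitarily equivalent to $T_c$. We work with
$$M=PQP+P^\perp Q^\perp P^\perp=1-(P-Q)^2 .$$
It commutes with $P$ and $Q$, and is unchanged if both sets are replaced by their complements. It is symmetric in $P$ and $Q$, so every statement below has a *dual* with space and frequency exchanged.

With $Y=P^\perp QP$, the operator $M(1-M)=Y^*Y+YY^*$ is trace class. For $0<\mu<1$, the operator $Y/\sqrt{\mu(1-\mu)}$ maps the $\mu$-eigenspace of $M$ in $\operatorname{ran}P$ unitarily onto that in $\operatorname{ran}P^\perp$. Hence $\operatorname{tr}f(M)=2\operatorname{tr}f(T)$ when $f(0)=f(1)=0$.

On $[0,1]$ let $\ell(t)=\log\frac{1-t}t$, and define
$$f_L(t)=1_{\{\ell(t)<L\}}-t,\qquad g_s(t)=\frac1{1+e^{\ell(t)-s}},\qquad y_S(t)=\min\{1,e^St,e^S(1-t)\}.$$
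We always take $S\ge1$. Note that $g_0(t)=t$, and that $|f_s|$ and $|g_s-g_0|$ are at most $y_{1+|s|}$. With the logistic density $\varpi(u)=1/(4\cosh^2(u/2))$,
$$N_c(L)-Vc^d=\tfrac12\operatorname{tr}f_L(M),\qquad g_s-g_0=\int f_{s-u}\,\varpi(u)\,du.\tag{2.1}$$

For real $w\in L^2\cap L^\infty$ write $w_\xi(x)=e^{i\xi\cdot x}w(x)$. Plancherel's theorem gives, for trace class $X$,
$$\operatorname{tr}(w^2X)=(2\pi)^{-d}\int\langle Xw_\xi,w_\xi\rangle\,d\xi.\tag{2.2}$$

### The boundary

The following facts hold for both sets. Since the boundary is Lipschitz,
$$|\{d_{\mathbf A}\le t\}|\lesssim R^{d-1}t+t^d,\qquad |\{d_{\mathbf A}\le t\}\cap U(x,r)|\lesssim t\,r^{d-1}\quad(t\le r).\tag{2.3}$$

In a chart where $\mathbf A$ is a subgraph in direction $e$, write points as $p+uv$, with $p\in\partial\mathbf A$ and $v=e/(e\cdot n(p))$. Then $v\cdot n(p)=1$, $|v|\lesssim1$, and Lebesgue measure is $d\sigma(p)\,du$. For $|u|<u_0R$, with $u_0$ small and fixed, $d_{\mathbf A}(p+uv)\asymp|u|$, and $p+uv\in\mathbf A$ exactly when $u<0$.

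Fix a smooth partition of unity for finitely many such charts of $A$, and dilate it. When an integrand on the boundary depends on $v$, we tacitly sum over the charts with these weights evaluated at $p$. Then
$$\int_{\partial\mathbf A}\int_{|u|<u_0R}F(p+uv)\,du\,d\sigma(p)=\int F\,\Theta\,dx,\qquad|\Theta-1|\lesssim\min(1,d_{\mathbf A}/R),\tag{2.4}$$
with $\Theta$ independent of $F$.

For almost every $p\in\partial A$ we have $d_A(p+uv)/|u|\to1$ as $u\to0$. By (2.4), uniformly for $0<\epsilon\le\frac12$,
$$|\{|d_{\mathbf A}-a|\le\epsilon a\}|\lesssim(\epsilon+o(1))\,aR^{d-1}\qquad(a/R\to0).\tag{2.5}$$

**Lemma 1.** Uniformly in $n$, the expression under the limit in (1.3) is $o(\log\frac1t)$. If $A$ is regular, it converges uniformly in $n$.

*Proof.* We have $K_{A,n}\le2/d_A$, and $\int_{d_A>\Lambda}K_{A,n}\le2|A|/\Lambda$ for $\Lambda>\operatorname{diam}A$. Apply (2.4) with $R=1$ to $F=1_{\{d_A>t\}}K_{A,n}$. The term $\int F(1-\Theta)$ converges uniformly as $t\to0$. In the boundary integral, replacing the condition $d_A>t$ by $|u|>t$ costs $o(1)$, by dominated convergence in the variable $u/t$.

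Let $\Lambda$ be large and $b=\Lambda\beta_A(p,\Lambda|u|)$. For $|\tau|\le\Lambda|u|/2$, the side of $\partial A$ containing $p+uv+\tau n$ is given by the sign of $u+\tau\,n\cdot n_A(p)$, unless that number has modulus at most $b|u|$. Integrating $\tau^{-2}$ gives
$$\Big|K_{A,n}(p+uv)-\frac{|n\cdot n_A(p)|}{|u|}\Big|\lesssim\frac{\Lambda^{-1}+\Lambda\beta_A(p,\Lambda|u|)}{|u|}.\tag{2.6}$$
(For $b>\frac12$ this is trivial.) Letting $t\to0$ and then $\Lambda\to\infty$ proves the first claim. For regular $A$ take $\Lambda\asymp|u|^{-\alpha/3}$. The integral over $p$ of the right side is then $O(|u|^{\alpha/3-1})$, which is integrable. ∎

## 3. A priori bounds

For $r>0$ there is a probability density $\eta$ whose inverse Fourier transform is supported in $|x|\le r/2$, and such that
$$\int_{|\xi|\ge t}\eta\le e^{-S}(\rho/t)^k\qquad\text{for } t\ge\rho:=C_kS/r.\tag{3.1}$$
To construct it, put $N=\lceil S\rceil+k$ and $l=r/(4\sqrt d)$. Let $h$ be the $L^2$-normalization of $\prod_j\cos^N(\pi x_j/2l)$ on $[-l,l]^d$, extended by zero. Parseval's identity on the cube gives $\|\partial_j^Nh\|\le(\pi N/2l)^N$. Then $\eta=|\hat h|^2$ satisfies (3.1) by Chebyshev's inequality.

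**Lemma 2.** If $\phi$ is supported in $\{d_{\mathbf A}\ge r\}$, then
$$\langle y_S(M)\phi,\phi\rangle\lesssim\int\big(1+r\,d_{\mathbf B}(\xi)/S\big)^{-k}|\hat\phi(\xi)|^2d\xi .$$

*Proof.* Since $M$ commutes with $P$, and by passing to complements, we may assume that $\phi$ is supported in $\mathbf A$. Let $G_1$ and $G_2$ be the parts of $\{d_{\mathbf B}>2\rho\}$ inside and outside $\mathbf B$, and let $G_3=\{d_{\mathbf B}\le2\rho\}$. Put $b_i=1_{G_i}*\eta$ and $\phi_i=b_i(D)\phi$. Each $\phi_i$ is supported in $\mathbf A$, so
$$\|y_S(M)^{1/2}\phi\|\le e^{S/2}\|Q^\perp\phi_1\|+e^{S/2}\|Q\phi_2\|+\|\phi_3\|.$$
By (3.1), both $b_1$ off $\mathbf B$ and $b_2$ on $\mathbf B$ are at most $e^{-S}(1+d_{\mathbf B}/\rho)^{-k}$. Also $b_3\lesssim(1+d_{\mathbf B}/\rho)^{-k}$. ∎

Together with (2.2) and (2.3), this gives, for bounded $\chi\ge0$ supported in $\{d_{\mathbf A}\ge r\}$,
$$\operatorname{tr}(\chi\,y_S(M))\lesssim\big(R^{d-1}S/r+(S/r)^d\big)\int\chi.\tag{3.2}$$
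Expanding in eigenfunctions shows that $|\operatorname{tr}(\chi f(M))|\le\operatorname{tr}(|\chi|\,y_S(M))$ whenever $|f|\le y_S$.

The region far from $\mathbf A$ needs a separate bound. Let $Z_\Lambda=1_{\{d_{\mathbf A}>\Lambda R\}}$.

**Lemma 3.** (a) If $S\ge c$, then $\operatorname{tr}\min(1,e^ST)\lesssim S^d$.

(b) There is $\Lambda_0$ such that $\operatorname{tr}(Z_\Lambda y_S(M))\lesssim Sc^{d-1}$ for $S\le2c$ and $\Lambda\ge\Lambda_0$. Moreover,
$$\lim_{\Lambda\to\infty}\ \limsup_{S/c\to0}\ \frac{\operatorname{tr}(Z_\Lambda y_S(M))}{Sc^{d-1}}=0 .$$

*Proof.* Call $\operatorname{rank}X_0+e^S\|X-X_0\|_{HS}^2$ the *cost* of approximating $X$ by $X_0$. By the Eckart–Young theorem, it bounds $\operatorname{tr}\min(1,e^SXX^*)$.

Put $t=S/R$. Let $G$ lie in a box whose sides are $O(t)$, one of them being $O(\theta t)$ with $\theta\le1$. We claim that $1_G\mathcal FP$ can be approximated at cost $C(\theta)S^d$, where $C(\theta)$ is bounded and tends to $0$ with $\theta$.

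After a rotation and a translation of $G$, the kernel is a constant times $\prod_je^{-ix_j\xi_j}$, with $|x_j\xi_j|\lesssim S$. Each factor is within $e^{-S}$ of a Taylor polynomial with $O(S)$ terms. This gives rank $O(S^d)$ and an error cost $\lesssim|G||\mathbf A|\lesssim\theta S^d$.

Now let $\epsilon>0$ and take $\theta$ small. In the thin direction $\lceil\epsilon S\rceil$ terms suffice, because the remainder is at most $(C\theta/\epsilon)^{\epsilon S}$. So the rank is $O(\epsilon S^d)$ if $S\ge1/\epsilon$. If $S<1/\epsilon$, the zero approximation costs $O(e^{1/\epsilon}\theta S^d)$. This proves the claim. Taking $G=\mathbf B$ gives (a).

For (b), write $Z=Z_\Lambda$. For large $\Lambda$ we have $Z\le P^\perp$, so $ZM(1-M)Z=XX^*$ with $X=ZQP$. Since $y_S(\mu)\le2\min(1,e^S\mu(1-\mu))$, Jensen's inequality in an eigenbasis of $XX^*$ in $\operatorname{ran}Z$ gives
$$\operatorname{tr}(Zy_S(M))\le2\operatorname{tr}\min(1,e^SXX^*).$$
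Take $\eta$ with $r=\Lambda R$. Then $\rho=\theta t$ with $\theta=C_k/\Lambda\le1$. By the support property of $\eta$,
$$X=Z\,b(D)P,\qquad b=1_{\mathbf B}-1_{\mathbf B}*\eta,\qquad|b|\le1 .$$
By (3.1) and (2.3), discarding $b$ on $\{d_{\mathbf B}>\rho\}$ costs $O(R^{2d-1}\rho)=O(\theta Sc^{d-1})$.

Let $\{q_i\}$ be a maximal $t$-separated subset of $\partial\mathbf B$. It has $O((c/S)^{d-1})$ points. Partition $\{d_{\mathbf B}\le\rho\}$ into sets $G_i\subset U(q_i,2t)$. They are disjoint, so their costs add, and the total is $O(Sc^{d-1})$.

If $U(q_i,t)$ contains a boundary point $q$ with $\beta_{\mathbf B}(q,5t)\le\theta$, then $G_i$ lies in a slab of width $12\theta t$, and its cost is $C(\theta)S^d$. The number of other indices is $\lesssim(c/S)^{d-1}\bar\beta_B(5S/c)/\theta$. Let $S/c\to0$ and then $\Lambda\to\infty$. ∎

## 4. The extremal problem and the local law

For measurable $E,G\subset\mathbb R^d$ and $\phi\in L^2(E)$ put
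$$m_s(E,G;\phi)=\langle g_s(1_E1_G(D)1_E)\phi,\phi\rangle,\qquad\|h\|_{E,s}^2=\int|h|^2e^{s1_{E^c}} .$$

**Lemma 4.** Let $W=e^{-s1_{E^c}/2}$, and let $\Pi$ be the orthogonal projection onto $W\operatorname{ran}1_G(D)$. Then
$$m_s(E,G;\phi)=\|\Pi\phi\|^2=\min\{\|h\|_{E,s}^2:\ \hat h=\hat\phi\text{ on }G\}.$$

*Proof.* In this proof write $P=1_E$ and $Q=1_G(D)$. On $\operatorname{ran}Q$ the operator $QW^2Q=e^{-s}+(1-e^{-s})QPQ$ is invertible, and $\Pi=WQ(QW^2Q)^{-1}QW$. Since $g_s(t)=t/(e^{-s}+(1-e^{-s})t)$, we get $P\Pi P=g_s(PQP)$.

Put $h=Wh'$. As $W\phi=\phi$, the constraint reads $QW(h'-\phi)=0$, that is, $\Pi h'=\Pi\phi$. The least value of $\|h'\|$ is $\|\Pi\phi\|$. ∎

Given $\lambda>0$, consider the inner set $\{\operatorname{dist}(\cdot,E^c)>\lambda\}$ and the outer set $\{\operatorname{dist}(\cdot,E)\le\lambda\}$. If $s\ge0$, call them $E^+$ and $E^-$ respectively. If $s<0$, exchange the names.

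**Lemma 5 (locality).** Let $|s|\le S$ and $0<\delta\le1$. Let $w\in C_c^\infty$ be supported in the inner set. Suppose that $G^-\subset G\subset G^+$ almost everywhere in the ball $U(\xi,2edS/(\delta\lambda))$. Then
$$m_s(E^-,G^-;w_\xi)-\mathcal E\le m_s(E,G;w_\xi)\le m_s(E^+,G^+;w_\xi)+\mathcal E,$$
where $\mathcal E=2\|w\|\,(2\delta\|w\|+\lambda S^{-1/2}\|\nabla w\|)$.

*Proof.* Each inequality compares pairs $(E_1,G_1)$ and $(E_2,G_2)$ such that $G_1\subset G_2$ in the ball and
$$s1_{E_1^c}(x)\le s1_{E_2^c}(x')\qquad\text{whenever }|x-x'|\le\lambda.\tag{4.1}$$
Let $N=\lceil S\rceil$. Let $y$ be the sum of $N$ independent random vectors, each uniform on the centered cube of half-side $\lambda/(N\sqrt d)$. Then $|y|\le\lambda$ and $\mathbb E|y|^2\le\lambda^2/N$. Its characteristic function satisfies $|b(\zeta)|\le(dN/(\lambda|\zeta|))^N$. Thus $|b(\zeta-\xi)|\le\delta e^{-S}$ for $\zeta$ outside the ball. Put
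$$\mathcal Bh=b(D-\xi)h=\mathbb E\,e^{iy\cdot\xi}h(\cdot-y).$$

Let $\phi=w_\xi$, and let $h_2$ be the minimizer for $(E_2,G_2)$. Then $\|h_2\|\le e^{S/2}\|w\|$. Define
$$h_1=\mathcal Bh_2+(\phi-\mathcal B\phi)-1_{G_1}(D)\mathcal B(h_2-\phi).$$
Then $\hat h_1=\hat\phi$ on $G_1$. We bound the three terms in the norm $\|\cdot\|_{E_1,s}$.

- By (4.1) and Minkowski's inequality, the first is at most $\|h_2\|_{E_2,s}$.
- By (4.1), the weight is at most 1 on the support of the second. Its norm is therefore at most $\mathbb E|y|\,\|\nabla w\|$.
- The third has spectrum in $G_1\setminus G_2$, hence outside the ball. Its norm is at most $e^{S/2}\cdot\delta e^{-S}\cdot2e^{S/2}\|w\|=2\delta\|w\|$.

Both values of $m_s$ are at most $\|w\|^2$, so the claim follows. ∎

**Lemma 6 (half-spaces).** Let $E$ or $E^c$ be bounded, and let $n$ be a unit vector. Let $w\in C_c^\infty$ be real and supported in the interior of $E$. There is a measure $\nu$ on $\mathbb R$, of mass $\|w\|^2$, such that for all $\xi$, $b$ and $y_0$,
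$$m_s(E,\{\zeta\cdot n<b\};w_\xi)=\nu\big((-\infty,\,b-\xi\cdot n)\big),$$
$$\int y\,d\nu=-\frac s{2\pi}\int w^2K_{E,n},\qquad\int(y-y_0)^2d\nu=\|\partial_nw\|^2+\Big\|\Big(y_0+\frac s{2\pi}K_{E,n}\Big)w\Big\|^2.\tag{4.2}$$

*Proof.* On each line parallel to $n$, write $1_{E^c}$ as a constant plus a compactly supported function $v$. Let $\vartheta=-\frac12\mathcal Hv$, where $\mathcal Hv(t)=\frac1\pi\,\mathrm{p.v.}\!\int v(t')(t-t')^{-1}dt'$. In the interior of $E$, differentiation gives $\partial_n\vartheta=K_{E,n}/2\pi$.

On each line, the function
$$We^{-is\vartheta}=\exp\big(-\tfrac s2(1_{E^c}-i\mathcal Hv)\big)$$
and its reciprocal are boundary values of bounded analytic functions in the lower half-plane. Multiplication by it therefore maps $\operatorname{ran}1_G(D)$ onto itself, where $G=\{\zeta\cdot n<b\}$. Hence $W\operatorname{ran}1_G(D)=e^{is\vartheta}\operatorname{ran}1_G(D)$, and Lemma 4 gives $m_s=\|1_G(D)e^{-is\vartheta}w_\xi\|^2$.

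Let $\nu$ be the spectral measure of $n\cdot D$ for the vector $e^{-is\vartheta}w$. Its moments follow from
$$n\cdot D\,(e^{-is\vartheta}w)=-e^{-is\vartheta}\Big(i\partial_nw+\frac s{2\pi}K_{E,n}w\Big).\qquad∎$$

Define
$$\mathcal K(x)=(2\pi)^{-d-1}\int_{\partial\mathbf B}K_{\mathbf A,n(q)}(x)\,d\sigma(q).$$

**Proposition 7 (local law).** Let $w$ be real and supported in $U(x_0,r)$, where $d_{\mathbf A}(x_0)\ge4r$. Suppose $|\partial^jw|\le C_jr^{-|j|}$ for all multi-indices $j$. For every real $s$, with $S=1+|s|$,
$$\Big|\operatorname{tr}\big(w^2(g_s(M)-M)\big)-s\int w^2\mathcal K\Big|\le S(rR)^{d-1}\,\omega\Big(\frac S{rR}\Big).$$
The function $\omega$ depends only on $A$, $B$ and the $C_j$. It is nondecreasing, $\omega(0+)=0$, and $\omega(\tau t)\le\tau^d\omega(t)$ for $\tau\ge1$. If $B$ is regular, then $\omega(t)\lesssim t^{\alpha/10}$ for $t\le2$.

*Proof.* Put $\rho=S/r$, $t=\rho/R$ and $\mathcal U=r^dR^{d-1}\rho=S(rR)^{d-1}$. Since $\rho\ge1/r$, Lemma 2 and the decay of $\hat w$ give
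$$|\langle(g_s(M)-M)w_\xi,w_\xi\rangle|\lesssim r^d(1+d_{\mathbf B}(\xi)/\rho)^{-k}.\tag{4.3}$$
So the error is always $O(\mathcal U(1+t^{d-1}))$.

We treat the case $x_0\in\mathbf A$ and put $E=\mathbf A$, $G=\mathbf B$. In the other case take complements and reverse the normals. The inner product in (4.3) is $(m_s-m_0)(E,G;w_\xi)$.

Let $0<\delta\le1$ with $t\delta^{-1/2}<u_0$. By (2.4) and (4.3), up to an error $O(\mathcal U(t+\delta^{1/2}))$ we may compute (2.2) by integrating over
$$\xi=q+uv,\qquad q\in\partial\mathbf B,\quad|u|\le\rho\delta^{-1/2}.$$

Fix $q$, put $n=n(q)$, and apply Lemma 5 with $\lambda=\delta r$. Its ball lies in $U(q,C\rho\delta^{-2})$, so we may take
$$G^\pm=\{(\zeta-q)\cdot n<\pm b(q)\},\qquad b(q)=C\rho\delta^{-2}\beta_{\mathbf B}(q,C\rho\delta^{-2}).$$
Let $\nu^\pm$ be the measures of Lemma 6 for $E^\pm$. Up to $O(\delta r^d)$, the number $m_s(E,G;w_\xi)$ lies between the two numbers $\nu^\pm((-\infty,-u\pm b(q)))$.

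Removing the shift $b(q)$ changes their integrals over $u$ by at most $b(q)\|w\|^2$. By (4.2),
$$\int_{\mathbb R}\Big(\nu^\pm((-\infty,-u))-1_{\{u<0\}}\|w\|^2\Big)du=\frac s{2\pi}\int w^2K_{E^\pm,n}.$$
The second moment of $\nu^\pm$ is $O(\rho^2r^d)$, so the range $|u|>\rho\delta^{-1/2}$ contributes $O(\delta^{1/2}\rho r^d)$. By (2.3),
$$\int w^2|K_{E^\pm,n}-K_{E,n}|\lesssim\int_{|\tau|\ge r}\big|U(x_0+\tau n,r)\cap\{d_{\mathbf A}\le\lambda\}\big|\frac{d\tau}{\tau^2}\lesssim\delta r^{d-1}.$$
Altogether,
$$\int_{|u|\le\rho\delta^{-1/2}}\big(m_s-1_{\{u<0\}}\|w\|^2\big)du=\frac s{2\pi}\int w^2K_{\mathbf A,n}+O\big(r^d(\delta^{1/2}\rho+b(q))\big).$$

Subtract the same formula with $s=0$ and the same $S$, and integrate over $q$. The total error is
$$\lesssim\mathcal U\,\big(t+\delta^{1/2}+\delta^{-2}\bar\beta_B(Ct\delta^{-2})\big).$$
This is $o(\mathcal U)$ if $t\to0$ and $\delta\to0$ slowly enough. For regular $B$, the choice $\delta=t^{\alpha/5}$ makes it $O(\mathcal Ut^{\alpha/10})$.

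Finally, let $\omega_0(t)$ be the supremum of the error divided by $\mathcal U$ over all data with $S/(rR)\le t$. Then $\omega(t)=\sup_{\tau\ge1}\tau^{-d}\omega_0(\tau t)$ has all the stated properties. ∎

We pass to sharp thresholds by a Fourier Tauberian argument of standard type.

**Lemma 8.** Let $F$ be nondecreasing and of polynomial growth, and let $\kappa\ge0$. Suppose $|F*\varpi(u)-\kappa u|\le\mathcal E(1+|u|)^{d+1}$ for all $u$. Then for every $\Omega\ge1$,
$$|F(0)|\lesssim\kappa/\Omega+e^{4\Omega}\mathcal E .$$

*Proof.* Fix an even positive Schwartz function $j$ with integral 1 and spectrum in $[-1,1]$. Put $j_\Omega(u)=\Omega j(\Omega u)$. The characteristic function of $\varpi$ is $\pi\tau/\sinh\pi\tau$. Hence $j_\Omega=\varpi*h$, where $h$ is even, $\int h=1$ and $|h(u)|\lesssim e^{4\Omega}(1+|u|)^{-k}$. So $F_\Omega=F*j_\Omega$ satisfies
$$|F_\Omega(u)-\kappa u|\lesssim e^{4\Omega}\mathcal E(1+|u|)^{d+1}.$$
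By monotonicity, $F(u+1/\Omega)-F(u)\lesssim F_\Omega(u+2/\Omega)-F_\Omega(u-1/\Omega)$. Summing such increments gives
$$|F(u)-F(0)|\lesssim(1+\Omega|u|)^{d+2}(\kappa/\Omega+e^{4\Omega}\mathcal E).$$
Integrating this against $j_\Omega$ bounds $|F_\Omega(0)-F(0)|$ as required. ∎

## 5. Splitting the trace

We work in two regimes.

- **(I)** $f=f_L$, $S=1+|L|\le2c$ and $a=2\sqrt S$.
- **(II)** $f$ is fixed and the Fourier transform of $\tilde f$ lies in $C_c^\infty$. Here $S=1$, $a\ge2$ is fixed and $c\to\infty$. Constants may depend on $f$.

In (II) we have $|f|\le\sum_{i\ge1}c_iy_i$ with rapidly decreasing $c_i$, because $y_i=1$ where $|\ell|\le i-1$.

Fix an even $\varphi\in C_c^\infty(U(0,1))$ with $\varphi\ge0$, $\psi:=\hat\varphi\ge0$ and $\int\varphi\psi=1$. For $z=(x,\xi)$ put $\varphi_z(y)=e^{i\xi\cdot y}\varphi(y-x)$, and define $\psi_z$ in the same way. Thus $\varphi_z$ has compact support and $\psi_z$ has compact spectrum. Set
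$$\Xi(z)=\langle f(M)\varphi_z,\psi_z\rangle,\qquad\chi_A=1_{\{d_{\mathbf A}>a\}}*(\varphi\psi),\qquad\chi_B=1_{\{d_{\mathbf B}>a\}}*(\varphi\psi).$$

By Plancherel's theorem $\Xi$ is integrable, and $(2\pi)^{-d}\int\Xi=\operatorname{tr}f(M)$. Restricting this integral to $d_{\mathbf A}(x)>a$ gives $\operatorname{tr}(\chi_Af(M))$. Restricting it to $d_{\mathbf B}(\xi)>a$ gives $\operatorname{tr}(\chi_B(D)f(M))$. Hence
$$\operatorname{tr}f(M)=\operatorname{tr}(\chi_Af(M))+\operatorname{tr}(\chi_B(D)f(M))+\mathcal Z,\tag{5.1}$$
where
$$\mathcal Z=(2\pi)^{-d}\int\Sigma_a(d_{\mathbf A}(x),d_{\mathbf B}(\xi))\,\Xi(z)\,dz,\qquad\Sigma_a(u,u')=1-1_{\{|u|>a\}}-1_{\{|u'|>a\}} .$$

Put $\kappa_A=\int_{d_{\mathbf A}>a}\mathcal K$. For regular sets, scaling and Lemma 1 give
$$\kappa_A=\frac{2c^{d-1}}{(2\pi)^{d+1}}\Big(I\log\frac Ra+\int_{\partial B}J_A(n_B)\,d\sigma+o(1)\Big)\qquad(a/R\to0).\tag{5.2}$$
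The bracket is $I\log(R/a)+O(1)$ for all $a\le3R$. For Lipschitz sets it is $(I+o(1))\log(R/a)$ as $a/R\to0$.

**Proposition 9.**

(a) In regime (I), $\operatorname{tr}(\chi_Af(M))=L\kappa_A+o(Sc^{d-1}\log(c/S))$ as $S/c\to0$.

(b) For regular sets this error is $O(Sc^{d-1})$ throughout regime (I). It is $o(Sc^{d-1})$ if $S\to\infty$ and $S/c\to0$.

(c) For regular sets, in regime (II), $\operatorname{tr}(\chi_Af(M))=\kappa_A\int\tilde f+c^{d-1}(O(1/a)+o(1))$.

*Proof.* Fix $\Lambda\ge\max(\Lambda_0,8)$. Take a smooth Whitney partition $\sum w_j^2=1$ of $\mathbb R^d\setminus\partial\mathbf A$, with $w_j$ adapted to boundedly overlapping balls $U(x_j,r_j)$, where $r_j=d_{\mathbf A}(x_j)/\Lambda$. Let $\chi$ be the sum of those $w_j^2$ whose supports meet $\{a\le d_{\mathbf A}\le\Lambda R\}$. Put $\kappa=\int\chi\mathcal K$ and $\mathcal L=\log(4c/S)$.

The radii involved occupy $O_\Lambda(\mathcal L)$ dyadic scales $r$, all satisfying $r\gtrsim_\Lambda\sqrt S$. By (2.3), each scale has $O_\Lambda((R/r)^{d-1})$ balls. So $\kappa\lesssim_\Lambda c^{d-1}\mathcal L$, and Proposition 7 gives, for every real $s$,
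$$\big|\operatorname{tr}(\chi(g_s(M)-M))-\kappa s\big|\lesssim_\Lambda Sc^{d-1}\mathcal L\,\omega\big(\sqrt{S/c}\big)\,(1+|s|/S)^{d+1}.\tag{5.3}$$

In regime (I), consider $F(u)=\operatorname{tr}(\chi f_{L+u}(M))-\kappa L$. It is nondecreasing, and has polynomial growth by (3.2). By (2.1), (5.3) and Lemma 8,
$$|\operatorname{tr}(\chi f_L(M))-\kappa L|\lesssim_\Lambda c^{d-1}\mathcal L\Big(\Omega^{-1}+e^{4\Omega}S\,\omega\big(\sqrt{S/c}\big)\Big).$$
This is $o(Sc^{d-1}\mathcal L)$ if $\Omega\to\infty$ slowly enough. For regular sets take $\Omega=1+\alpha\mathcal L/200$. The bound becomes $O_\Lambda\big(c^{d-1}(1+S(S/c)^{\alpha/40})\big)$.

In regime (II), write $-\tilde f'=h*\varpi$ with $h$ Schwartz. Since $f=-\int\tilde f'(L)f_L\,dL$, we have
$$f=\int h(s)(g_s-g_0)\,ds,\qquad\int s\,h(s)\,ds=\int\tilde f .$$
For regular sets, (5.3) then gives $\operatorname{tr}(\chi f(M))=\kappa\int\tilde f+o(c^{d-1})$.

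It remains to replace $\chi$ by $\chi_A$ and $\kappa$ by $\kappa_A$. The functions $\chi$, $\chi_A$ and $1_{\{d_{\mathbf A}>a\}}$ take values in $[0,1]$ and agree outside two regions.

The first is the shell $|d_{\mathbf A}-a|\le\epsilon a$, where $\epsilon=\max(1/a,2/\Lambda)$. There $\mathcal K\lesssim R^{d-1}/a$. By (3.2) and (2.3) the shell contributes $O(Sc^{d-1})$. By (2.5) it contributes $O((\epsilon+o(1))Sc^{d-1})$ as $a/R\to0$.

The second is $\{d_{\mathbf A}>\Lambda R\}$. The integral of $\mathcal K$ over it is $O(c^{d-1}/\Lambda)$, and Lemma 3(b) controls the trace.

In regime (II) we apply these bounds to each $y_i$ and sum. The sum is dominated, since $\operatorname{tr}(Z_\Lambda y_i(M))\lesssim i^dc^{d-1}$ for all $i$ by Lemma 3. A fixed $\Lambda$ now gives (a) and the first part of (b). For the remaining claims, take the stated limit first and then let $\Lambda\to\infty$. ∎

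## 6. The overlap term

**Proposition 10.** In regime (I), $\mathcal Z=O(Sc^{d-1})$. If also $S\to\infty$ and $S/c\to0$, then
$$\mathcal Z=\frac{2Lc^{d-1}}{(2\pi)^{d+1}}\Big(\iint\gamma\log\frac{2\pi e\,a^2}{\gamma|L|}\,d\sigma\,d\sigma+o(1)\Big).\tag{6.1}$$
In regime (II),
$$\mathcal Z=\frac{2c^{d-1}}{(2\pi)^{d+1}}\Big(\int\tilde f(L)\iint\gamma\Big[\log\frac{a^2}\gamma-\operatorname{Re}\frac{\Gamma'}{\Gamma}\Big(\frac12+\frac{iL}{2\pi}\Big)\Big]d\sigma\,d\sigma\,dL+O(1/a)+o(1)\Big).\tag{6.2}$$

*Proof.* **Step 1: domination.** The factor $\Sigma_a$ vanishes unless both distances are at most $a$ or both exceed $a$. In the first case use $|\Xi|\lesssim1$. In the second use
$$|\Xi|^2\le\langle|f|(M)\varphi_z,\varphi_z\rangle\,\langle|f|(M)\psi_z,\psi_z\rangle,$$
and apply Lemma 2 and its dual with $r=a/2$. This gives
$$|\Sigma_a\Xi|\lesssim(1+d_{\mathbf A}(x)/a)^{-k}(1+d_{\mathbf B}(\xi)/a)^{-k}.\tag{6.3}$$
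In regime (II) the constant may depend on $a$. In regime (I), (6.3) and (2.3) give $|\mathcal Z|\lesssim(aR^{d-1})^2=4Sc^{d-1}$.

By (6.3), we may use the coordinates (2.4) in both variables and pass to pointwise limits. Fix $p\in\partial A$ and $q\in\partial B$ at which $\beta_A$ and $\beta_B$ tend to zero. Write $n=n_A(p)$ and $n'=n_B(q)$. We shall use the identity
$$\iint\Sigma_a(u,u')\,\varsigma(uu'/\gamma)\,du\,du'=2\gamma\int\varsigma(y)\log\frac{a^2}{\gamma|y|}\,dy\qquad(\gamma>0),\tag{6.4}$$
valid for bounded, rapidly decreasing $\varsigma$. It follows from the substitution $u'=\gamma y/u$.

**Step 2: proof of (6.1).** We may assume that $L$ has constant sign, so that $L/a^2\to\pm\frac14$. Let
$$x=Rp+auv,\qquad\xi=Rq+au'v',$$
with $u,u'\neq0$ fixed. Let $s$ be $L$ or $0$, and let $s_0=\lim s/a^2$. We claim that
$$\frac{\langle g_s(M)\varphi_z,\varphi_z\rangle}{\|\varphi\|^2}\to\begin{cases}1,&2\pi uu'+s_0\gamma>0,\\0,&2\pi uu'+s_0\gamma<0.\end{cases}\tag{6.5}$$

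By passing to complements we may assume $u<0$. Apply Lemma 5 to $E=\mathbf A$, $G=\mathbf B$ and $w=\varphi(\cdot-x)$, with $\lambda=\delta a$ and $\delta$ small and fixed. Its error is $O(\delta)$. Its ball has radius $O(a/\delta^2)$ and $a/R\to0$, so we may take $G^\pm=\{(\zeta-Rq)\cdot n'<\pm o(a)\}$.

On each fixed ball, the sets $(E^\pm-Rp)/a$ lie between the half-spaces $\{y\cdot n<\pm(\delta+o(1))\}$. As in (2.6), it follows that
$$aK_{E^\pm,n'}=\gamma/|u|+O_u(\delta)+o(1)\qquad\text{on }\operatorname{supp}w .$$
By (4.2), the second moment of $\nu^\pm$ about $-as_0\gamma/(2\pi|u|)$ is $a^2(O_u(\delta^2)+o(1))$. The comparison values in Lemma 5 are $\nu^\pm((-\infty,-au'+o(a)))$. Chebyshev's inequality, followed by $\delta\to0$, proves (6.5).

We have $1_{\{\ell<L\}}\le2g_L$ and $1_{\{\ell\ge L\}}\le2(1-g_L)$. So by (6.5), for almost every $(u,u')$, each of the vectors $1_{\{\ell<L\}}(M)\varphi_z$ and $M\varphi_z$ is asymptotic in norm to $\varphi_z$ or to $0$. With $s_0=\lim L/a^2$, we conclude that
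$$\Xi\to\varsigma(uu'/\gamma),\qquad\varsigma(y)=1_{\{y>-s_0/2\pi\}}-1_{\{y>0\}} .$$
The limit is $0$ if $\gamma=0$. By (6.4), its integral against $\Sigma_1$ is
$$\frac{\gamma s_0}{\pi}\log\frac{2\pi e}{\gamma|s_0|}.$$
The Jacobian of our coordinates is $a^2c^{d-1}$, and (6.1) follows.

**Step 3: proof of (6.2).** Now let $x=Rp+uv$ and $\xi=Rq+u'v'$. After the phase-space translation by $(Rp,Rq)$, the projections $P,Q$ converge strongly to $1_{\{n\cdot x<0\}}$ and $1_{\{n'\cdot D<0\}}$. So $f(M)$ converges strongly to $f(M_0)$, where $M_0$ is built from these two projections. If $\gamma=0$, they commute and $f(M_0)=0$.

Let $\gamma>0$. A linear change of variables reduces the pair to two half-lines. The Fourier transform of $x_+^{-1/2+i\eta}$ has squared modulus $\xi^{-1}(1+e^{-2\pi\eta})^{-1}$ for $\xi>0$. The Mellin transform therefore gives
$$M_0=(1+e^{-2\pi H})^{-1},$$
where $H$ is the dilation generator with Weyl symbol $y=(n\cdot x)(n'\cdot\xi)/\gamma$.

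From the kernel of a dilation, the Weyl symbol of $e^{i\tau H}$ is $e^{2iy\tanh(\tau/2)}/\cosh(\tau/2)$. Put $F(\eta)=\tilde f(-2\pi\eta)$. Then $f(M_0)=F(H)$ has Weyl symbol $\varsigma(y)$, where $\varsigma$ is the Schwartz function with spectrum in $(-2,2)$ given by
$$\int\varsigma(y)e^{-i\zeta y}dy=\cosh\frac\tau2\int F(\eta)e^{-i\tau\eta}d\eta,\qquad\zeta=2\tanh\frac\tau2 .$$
In particular, $\int\varsigma=\int F=\frac1{2\pi}\int\tilde f$.

Next use $\log|y|=\int_0^\infty(e^{-\zeta}-\cos\zeta y)\,d\zeta/\zeta$. Since $d\zeta/\zeta=d\tau/\sinh\tau$, and $\zeta/\tau\to1$ at $0$,
$$\int\varsigma(y)\log|y|\,dy=\int F(\eta)\int_0^\infty\Big(\frac{e^{-\tau}}\tau-\frac{\cos\tau\eta}{2\sinh(\tau/2)}\Big)d\tau\,d\eta=\int F(\eta)\operatorname{Re}\frac{\Gamma'}\Gamma\Big(\frac12+i\eta\Big)d\eta.\tag{6.6}$$
The last equality is Gauss's integral for the digamma function.

The limit of $\Xi$ is $b*\mathcal W$, where $b(u,u')=\varsigma(uu'/\gamma)$. Here $\mathcal W$ is the push-forward of the cross-Wigner function of $\varphi$ and $\psi$ under $(x,\xi)\mapsto(n\cdot x,n'\cdot\xi)$. It is an even Schwartz function whose two marginals are probability densities supported in $[-1,1]$. Consequently
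$$|\Sigma_a*\mathcal W-\Sigma_a|\le1_{\{||u|-a|\le1\}}+1_{\{||u'|-a|\le1\}} .$$
The integral of the right side against $|b|$ is $O(1/a)$, uniformly in $\gamma$. Therefore
$$\iint\Sigma_a\,(b*\mathcal W)=\iint(\Sigma_a*\mathcal W)\,b=\iint\Sigma_a\,b+O(1/a).$$
To justify the first equality, restrict both integrals to $[-l,l]^2$. By Fubini's theorem they then differ by at most
$$C\iint|b|\,\big(1+|\max(|u|,|u'|)-l|\big)^{-k}\,du\,du'=O(1/l).$$
Both integrands are integrable over the plane, the first by (6.3), so we may let $l\to\infty$. Now (6.4) and (6.6) give (6.2). ∎

## 7. Proofs of the theorems

**Theorems 1 and 2.** In regime (I), insert Proposition 9, its dual, and the bound $\mathcal Z=O(Sc^{d-1})$ into (5.1). Use (2.1), (5.2) and the identity $2\log(R/a)=\log(c/4S)$. Proposition 9(a) then gives Theorem 1. Proposition 9(b) gives the first assertion of Theorem 2, since $L\log(S/|L|)=O(1)$.

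If $S\to\infty$ and $S/c\to0$, use (6.1) for $\mathcal Z$. Then $N_c(L)-Vc^d$ equals $Lc^{d-1}(2\pi)^{-d-1}$ times
$$I\log\frac c{a^2}+\int_{\partial B}J_A(n_B)\,d\sigma+\int_{\partial A}J_B(n_A)\,d\sigma+\iint\gamma\log\frac{2\pi e\,a^2}{\gamma|L|}\,d\sigma\,d\sigma+o(1).$$
The parameter $a$ cancels, leaving $I\log(2\pi ec/|L|)+J+o(1)$. ∎

**Theorem 3.** First let $f$ be as in regime (II). Combine (5.1), (5.2), (6.2), Proposition 9(c) and its dual. Again $a$ cancels from the main terms, and we obtain the stated formula with error $c^{d-1}(O(1/a)+o(1))$. Since $a$ is arbitrary, the theorem holds for such $f$.

For general $f$, write the claimed main term as $\int\tilde f\,\mathcal D_c\,dL$, and put
$$\mathcal R_c(L)=N_c(L)-Vc^d-\int_0^L\mathcal D_c .$$
Then $|\mathcal R_c(L)|\lesssim c^{d-1}(1+|L|)^{d+1}$. This follows from Theorem 2 when $|L|\le c$, and from Lemma 3(a) when $|L|>c$. Integration by parts gives
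$$\Big|\operatorname{tr}f(T_c)-\int\tilde f\,\mathcal D_c\Big|=\Big|\int\tilde f'\,\mathcal R_c\Big|\lesssim c^{d-1}\int|\tilde f'|(1+|L|)^{d+1}dL .$$

The functions of regime (II) are dense in the norm on the right. Indeed, $\tilde f'$ has mean zero, so it can be approximated by mean-zero $C_c^\infty$ functions. Their primitives lie in $C_c^\infty$, and can be approximated in the Schwartz topology by functions with compact spectrum. The formula therefore extends to every admissible $f$. ∎
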